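\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bff}{{\bf f}}
\newcommand{\bb}{{\bf b}}
\newcommand{\be}{{\bf e}_1}
\newcommand{\bphi}{{\boldsymbol\phi}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[The Landau--Levich--Derjaguin and Bretherton laws]{The Landau--Levich--Derjaguin and Bretherton Laws for Viscous Flow with a Free Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


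\begin{abstract}
A plate pulled out of a bath, or the wall of a tube swept by a long bubble, retains a thin liquid film. Formal matched asymptotics predict that its thickness is proportional to $\Ca^{2/3}$, where $\Ca$ is the capillary number. We prove that, for all small $\Ca$, both free boundary problems have steady solutions which obey these laws, with the predicted constants and with an error $O(\Ca^{4/3})$. For the plate we treat the Stokes equations and also obtain Wilson's correction of order $\Ca$. For the tube we treat the Navier--Stokes equations at small Reynolds number and also obtain the pressure jump at the tip. The proof adapts the method of auxiliary functions and energy iteration, developed for the stress between adjacent rigid inclusions, to a narrow region whose shape is unknown.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Problem Formulation}
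Let a plate be drawn vertically, with speed $U$, out of a wetting liquid of viscosity $\mu$, density $\rho$ and surface tension $\gamma_0$. Landau and Levich \cite{LL} and Derjaguin \cite{De} predicted that it carries a film of thickness $0.946\,\ell_c\,\Ca^{2/3}$ when $\Ca=\mu U/\gamma_0$ is small. Here $\ell_c=\sqrt{\gamma_0/\rho g}$ is the capillary length. Bretherton \cite{Br} found the companion law $1.34\,R\,\Ca^{2/3}$ for the film left by a long bubble in a tube of radius $R$. Both formulas come from matching a solution of a lubrication equation to a static meniscus. The matching was turned into a systematic formal expansion by Wilson \cite{Wi} and by Park and Homsy \cite{PH}. We refer to \cite{RS} for computations with the full equations and to \cite{RB} for experiments and applications.

Several neighbouring questions have rigorous answers. Third-order equations of draining and coating were analysed in \cite{Tr}. Steady viscous flows with a capillary surface were constructed by Pukhnachev \cite{Pu} and Solonnikov \cite{So1,So2}; see \cite{NP} for unbounded layers and \cite{FV,So3} for coating flows and menisci with a contact point. These works perturb a given equilibrium or parallel flow. G\"unther and Prokert \cite{GP} justified the thin-film limit of the Stokes flow with surface tension. Closest to our purpose is the work of Stevenson and Tice \cite{ST}, who obtained travelling bores of the Navier--Stokes equations from heteroclinic orbits of a shallow water model. In \cite{GP,ST} the whole fluid is thin. In the two coating problems, a film which disappears as $\Ca\to0$ is joined to a meniscus of unit size, and this junction selects the thickness. As far as we know, neither the existence of these flows nor the two laws had been proved from the Stokes or Navier--Stokes equations.

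We prove both by a method from the theory of composites. To estimate the stress between two adjacent rigid particles, Li and Xu \cite{LX} construct an explicit divergence-free field, polynomial in the normalized transverse variable, together with a pressure that cancels the largest part of its Laplacian. They control the remainder on the scale of the local gap by the energy iteration of \cite{LLBY,BLL}. We show that this idea also determines the stress on a free surface, and does so accurately enough to find the surface.

We write $x$ for the coordinate along the wall, $\be$ for its direction and $y$ for the distance to the wall. The film lies towards $x=-\infty$, and $h>0$ is its unknown limiting thickness. The unit of velocity is $U$. There are two problems.
\begin{itemize}
\item[(P)] \emph{The plate.} Here $d=2$, $D=\{y>0\}$, the $x$-axis points downwards, the unit of length is $\ell_c$, and we set $B=1$, $\Rey=0$.
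\item[(T)] \emph{The tube.} Here $d=3$, the frame moves with a semi-infinite bubble, and the unit of length is the radius of the bubble at $x=-\infty$. With $r$ the distance to the axis, $D=\{r<1+h\}$ and $y=1+h-r$. We set $B=0$ and $\Rey=\rho UR/\mu$. All fields are axisymmetric without swirl.
\end{itemize}
The liquid occupies $\Omega\subset D$, with $\partial\Omega=\partial D\cup\Gamma$. Let $\nu$ be the outer normal on the free surface $\Gamma$, and let $\kappa=-\operatorname{div}_\Gamma\nu$. Put $e(\bu)=\frac12(\nabla\bu+(\nabla\bu)^{\mathrm T})$ and $\sigma[\bu,p]=2e(\bu)-p\mathbb I$, where the hydrostatic part has been removed from $p$. The flow satisfies
\begin{equation}\label{flow}
\begin{cases}
\nabla\cdot\sigma[\bu,p]=\frac{\Rey}{1+h}\,\bu\cdot\nabla\bu,\quad\nabla\cdot\bu=0,&\text{in }\Omega,\\
\bu=-\be,&\text{on }\partial D,\\
\bu\cdot\nu=0,\quad(\sigma[\bu,p]\nu)_{\tan}=0,&\text{on }\Gamma,
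\end{cases}
\end{equation}
and the surface is determined by
\begin{equation}\label{normal}
\Ca\;\nu\cdot\sigma[\bu,p]\nu=\kappa+Bx\quad\text{on }\Gamma.
\end{equation}
The conditions at infinity are the following.
\begin{itemize}
\item[(I1)] As $x\to-\infty$, the thickness tends to $h$ and $\bu$ approaches the parallel flow $\big(-1+3\beta(\frac yh-\frac{y^2}{2h^2})\big)\be$, where $\beta=Bh^2/(3\Ca)$.
\item[(I2)] In (P), the other end of $\Gamma$ is asymptotic to a horizontal line, $\bu$ is bounded, and $|\nabla\bu|+|p|=O(|(x,y)|^{-1})$ in the bath. In (T), as $x\to+\infty$, $\bu$ approaches the Poiseuille flow $\big(-1+\frac{2}{(1+h)^2}(1-\frac{r^2}{(1+h)^2})\big)\be$.
\end{itemize}
Fix $\alpha\in(0,1)$. A \emph{solution} is a quadruple $(h,\Gamma,\bu,p)$ satisfying all these conditions, with $\Gamma$ of class $C^{3,\alpha}$, $\bu\in C^{2,\alpha}_{\rm loc}(\overline\Omega)$ and $p\in C^{1,\alpha}_{\rm loc}(\overline\Omega)$. A constant is \emph{universal} if it depends at most on $\alpha$. We write $f\asymp g$ for $g/C\le f\le Cg$.

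\subsection{The Landau--Levich--Derjaguin Law}
The constants in our results come from a single profile. For $\xi\ge0$ let
$$F(\xi)=\frac{\xi}{(1+\xi)^3},\qquad G(\xi)=1-\frac1{(1+\xi)^3}.$$
By Lemma \ref{lemz} below, there are unique functions $z$ and $z_1$ with
\begin{align}
z''&=\frac{F}{\sqrt{2z}},&&z\asymp\frac{\xi^2}{1+\xi},\label{defz}\\
z_1''&=-\frac{z''}{2z}\,z_1-\frac{G}{\sqrt{2z}},&&|z_1|\le Cz\sqrt{1+\xi}.\label{defz1}
\end{align}
Define
$$A=\int_0^\infty z''\dd\xi,\quad A_1=\int_0^\infty\sqrt{2z}\,\Big(G'-\frac{z_1}{2z}F'\Big)\dd\xi,\quad A_2=\int_0^\infty(1+\xi)z''\dd\xi.$$
If $H>1$ solves $H'=\sqrt{2z(H-1)}$, then $H'''=(H-1)/H^3$, $H(-\infty)=1$ and $H''(+\infty)=A$. Thus $A$ is the classical constant of Landau and Levich.

\begin{theorem}\label{thmP}(Plate)
There are universal constants $c_0,C>0$ such that, for every $0<\Ca<c_0$, problem {\rm(P)} has a solution with
$$\Big|\,h-\frac{A}{\sqrt2}\,(3\Ca)^{2/3}-\frac{3AA_1}{2\sqrt2}\,\Ca\,\Big|\le C\,\Ca^{4/3}.$$
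\end{theorem}

\begin{remark}
The approximate values $A\approx0.643$, $A_1\approx-0.16$ and $A_2\approx1.86$ play no role in the proofs. They give $h\approx0.946\,\Ca^{2/3}-0.11\,\Ca$, which is the formal expansion of \cite{Wi}.
\end{remark}

\subsection{The Bretherton Law}

\begin{theorem}\label{thmT}(Tube)
There are universal constants $c_0,C>0$ such that, for every $0<\Ca<c_0$ and $0\le\Rey\le c_0$, problem {\rm(T)} has a solution with the following properties.

(i) The ratio of the film thickness to the tube radius satisfies
$$\Big|\frac{h}{1+h}-A\,(3\Ca)^{2/3}\Big|\le C\,\Ca^{4/3}.$$

(ii) The pressure jump at the tip in units of $\gamma_0/R$, namely $\Delta P=-(1+h)\,\Ca\,p({\rm tip})$, satisfies
$$\big|\Delta P-2-2A_2(3\Ca)^{2/3}\big|\le C\,\Ca.$$
\end{theorem}

\begin{remark}
The proofs also justify the two expansions that are matched in the formal argument; see \eqref{outer} and \eqref{inner}. We do not prove uniqueness or stability. For the plate, the law should not be expected of all steady states, since the lubrication model has a further family of thickness $\Ca^{1/2}$ \cite{SZ}.
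\end{remark}

\subsection{Difficulties and Strategy}
Following \cite{Pu,So1}, we first solve \eqref{flow} for a given surface and then use \eqref{normal} to find a new surface. Three difficulties arise.

First, the left side of \eqref{normal} is not small. It changes by an amount of order one across a region of length $\Ca^{1/3}$, so we need its leading term. Let $\delta$ be the local thickness and $t=\delta-h$. We build a pair $(\bv,\bar p)$ in the manner of \cite{LX}, now with a shear-free profile, and run the energy iteration with the weight $t$. This gives the gradient of the normal stress with a \emph{relative} error $O(\delta)$, all the way to $x=-\infty$.

Second, the surface equation is of third order on a line and involves several scales. Because the error above is relative, we can work with monotone films and use $t$ as the independent variable, a familiar device for thin-film equations (see, e.g., \cite{GGO}). For $Z=1-\cos\theta$, where $\theta$ is the inclination, the principal part is then $Z''=3\Ca\,t\delta^{-3}(2Z)^{-1/2}$. The associated integral operator is decreasing and homogeneous of degree $-\frac12$, so it halves distances in Thompson's metric \cite{Th}. This replaces the matching.

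Third, $h$ is unknown. We treat the coefficient of the stress in \eqref{normal} as a free multiplier, fix it by a solvability condition at the far end of the meniscus, and adjust $h$ until the multiplier has the prescribed value.

Section \ref{sec2} states three propositions and deduces the theorems from them. Section \ref{sec3} treats the limiting profile and the linear theory. The three propositions are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\section{Main Ingredients of the Proofs}\label{sec2}

\subsection{Description of the Free Surface}
Let $0<h\le\frac14$. Put $J=(0,\infty)$ in (P) and $J=(0,1]$ in (T). We parametrize $\Gamma$ by $t=y-h\in J$ and write $\delta=h+t$. Primes on functions of $t$ denote $\mathrm d/\mathrm dt$. In (T) we have $r=1-t$ on $\Gamma$. Our unknown is the excess curvature $k=\kappa-(d-2)$. Given $k$, set
\begin{equation}\label{defZ}
Z=\int_0^tk\dd s\ \ \text{in (P)},\qquad Z=\frac1{1-t}\Big(\int_0^tk(s)(1-s)\dd s-\frac{t^2}2\Big)\ \ \text{in (T)},
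\end{equation}
and
$$\theta=\arccos(1-Z),\quad X(t)=\int_{1/2}^t\cot\theta\dd s,\quad\Gamma=\{x=X(t),\ y=h+t:\ t\in J\}.$$
The gas occupies $\{y>h,\ x<X(y-h)\}$. This surface has curvature $Z'$ in (P) and $Z'+r^{-1}\cos\theta$ in (T), which is $d-2+k$ in both cases.

We use the weights and the local H\"older norm
$$\varrho=\delta^{-3/2}(1+t)^{-1/2},\qquad\varsigma=t\min\{\sqrt\delta,1\},$$
$$\langle f\rangle(t)=|f(t)|+\varsigma(t)^\alpha\sup\Big\{\frac{|f(t)-f(s)|}{|t-s|^\alpha}:\ s\in J,\ 0<|s-t|\le\frac{\varsigma(t)}2\Big\}.$$

\begin{definition}
Let $M\ge1$. We write $k\in\mathcal A(h,M)$ if $k\in C(\overline J)\cap C^1(J)$ and
\begin{itemize}
\item[(A1)] $\frac{t^2}{M\delta}\le Z\le\frac34$ for $t\le\frac12$, while $\frac1M\le Z\le\frac32$ and $|Z-1|\le Mt^{-2}$ for $t\ge\frac12$;
\item[(A2)] $|k|\le\frac{Mt}{\delta(1+t)}$ and $\langle k'\rangle\le M\varrho$ on $J$;
\item[(A3)] in (T), $\int_0^1k(s)(1-s)\dd s=\frac12$ and $k'(1)=0$.
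\end{itemize}
\end{definition}

Condition (A3) closes the bubble smoothly on the axis. For $k\in\mathcal A(h,M)$ we have, with constants depending on $M$,
\begin{equation}\label{slope}
Z\asymp\frac{t^2}\delta,\qquad\cot\theta\asymp\frac{\sqrt\delta}t,\qquad\cot\theta=\frac{1+O(\delta)}{\sqrt{2Z}},\qquad0<t\le\frac12.
\end{equation}
Hence $X$ maps $(0,\frac12]$ increasingly onto $(-\infty,0]$. So $t$ and $\delta$ are functions of $x$ in the \emph{film}
$$\Omega_-=\{x<0,\ 0<y<\delta(x)\}.$$

The static meniscus is denoted by $\bar k,\bar Z,\bar\theta$, and $\kappa_0=\bar k(0)$. In (T) it is the hemisphere $\bar k=1$, $\bar Z=t$, so $\kappa_0=1$. In (P) it is given by
\begin{equation}\label{static}
\bar Z=1-\cos\bar\theta,\qquad\bar Z'=\bar k=\sqrt{2(1-\sin\bar\theta)},\qquad\bar Z(0)=0,
\end{equation}
so $\bar\theta$ increases from $0$ to $\pi/2$ and $\kappa_0=\sqrt2$.

\subsection{Auxiliary Functions and Main Estimates}
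For the moment, $\beta$ in (I1) is a free parameter, with $\beta\in[0,1]$ in (P) and $\beta=0$ in (T). In the film define
$$\Phi=a\cdot\Big(\frac32\Big(\frac y\delta\Big)^2-\frac12\Big(\frac y\delta\Big)^3\Big),\qquad a=\begin{cases}t+\beta h,&\text{in (P)},\\ t-t^2/2,&\text{in (T)},\end{cases}$$
where $t=t(x)$ and $\delta=\delta(x)$. In $(x,y)$-components, let
\begin{equation}\label{defv}
\bv=-\be+r^{2-d}\,(\Phi_y,-\Phi_x),\qquad\bar p=-\int_0^x\frac{3a}{\delta^3}\dd x-\Phi_{xy}.
\end{equation}
This field is divergence free, equals $-\be$ on the wall and is tangent to $\Gamma$. The first term of $\bar p$ is the lubrication pressure. The second is the corrector of \cite{LX}: in the plane it equals $\partial_y\bv^{(2)}$. Without it the residual would be larger by a factor $\delta^{-1/2}$, which would hide the second term in Theorem \ref{thmP}.

For a solution of \eqref{flow}, regard $\Sigma=\nu\cdot\sigma[\bu,p]\nu$ as a function of $t$, and put
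\begin{equation}\label{defS}
S=\frac13\Sigma'-\frac{\beta h}{\delta^3}\cot\theta.
\end{equation}

\begin{prop}\label{propS}
For every $M$ there are $c_M,C_M>0$ with the following property. If $h,\Rey\le c_M$ and $k\in\mathcal A(h,M)$, then \eqref{flow}, {\rm(I1)}, {\rm(I2)} has a solution $(\bu,p)\in C^{2,\alpha}_{\rm loc}(\overline\Omega)\times C^{1,\alpha}_{\rm loc}(\overline\Omega)$ such that
\begin{equation}\label{key}
\Big\langle S-\frac t{\delta^3}\cot\theta\Big\rangle\le C_M\,\varrho\quad\text{on }J.
\end{equation}
In {\rm(T)}, $S(1)=0$ and $|\nabla\bu|\le C_M$ at the tip. For fixed $M$, $\Rey$ and $t$, the value $S(t)$ is continuous in $(h,\beta,k)$, where $k$ carries the topology of locally uniform convergence.
\end{prop}

From now on $S$ refers to this solution. Let $G_h(t)=G(t/h)=1-h^3/\delta^3$. If $\beta=Bh^2/(3\Ca)$, then the $t$-derivative of \eqref{normal} is
\begin{equation}\label{red}
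k'=\lambda S-B\,G_h\cot\theta
\end{equation}
with $\lambda=3\Ca$. We first solve \eqref{red} with $\lambda$ free. Set
$$\lambda_0=3\Ca,\qquad h_0=A\lambda_0^{2/3}/\kappa_0.$$

\begin{prop}\label{propfix}
There are universal $M$, $c_0$ and $C$ such that, if $0<\Ca<c_0$ and $\Rey\le c_0$, then \eqref{red} holds for some $h\in[h_0/2,2h_0]$, $k\in\mathcal A(h,M)$ and $\lambda>0$, with $\beta=Bh^2/\lambda_0$. Moreover,
\begin{equation}\label{alt}
h=2h_0\ \text{ if }\lambda<\lambda_0,\qquad h=h_0/2\ \text{ if }\lambda>\lambda_0,
\end{equation}
and
\begin{equation}\label{outer}
|Z-\bar Z|\le Ch(1+t)^{-2}\quad\text{on }J.
\end{equation}
\end{prop}

The next result applies to every admissible solution of \eqref{red}, however it was obtained.

\begin{prop}\label{propasy}
Let $k\in\mathcal A(h,M)$ and $\lambda>0$ satisfy \eqref{red}, with $h$ and $\Rey$ small in terms of $M$. Then, with constants depending only on $M$, we have $\lambda\asymp h^{3/2}$ and
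\begin{equation}\label{inner}
Z=\lambda^{2/3}\Big(z(t/h)+\frac{Bh^2}\lambda\,z_1(t/h)\Big)+O(t^2),\qquad0<t\le\frac12.
\end{equation}
Furthermore,
\begin{align}
h&=\frac A{\sqrt2}\lambda^{2/3}+\frac{AA_1}{2\sqrt2}\lambda+O(\lambda^{4/3})&&\text{in {\rm(P)}},\label{lawP}\\
h&=A\lambda^{2/3}+O(\lambda^{4/3}),\quad k(1)=1+2(A_2-A)\lambda^{2/3}+O(\lambda)&&\text{in {\rm(T)}}.\label{lawT}
\end{align}
\end{prop}

\subsection{Completion of the Proofs of Theorems \ref{thmP} and \ref{thmT}}

\begin{proof}[Proof of Theorems \ref{thmP} and \ref{thmT}]
Take $(h,k,\lambda)$ from Proposition \ref{propfix}. By Proposition \ref{propasy},
$$h/h_0=(\lambda/\lambda_0)^{2/3}\big(1+O(h_0^{1/2})\big).$$
For small $\Ca$ this excludes both cases in \eqref{alt}. So $\lambda=\lambda_0$, and \eqref{normal} holds up to an additive constant. We remove the constant by a translation in $x$ in (P), and by adding a constant to $p$ in (T). This gives a solution, and \eqref{lawP}, \eqref{lawT} give the expansions of $h$.

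In (T), \eqref{normal} and the bound on $\nabla\bu$ yield $-\Ca\,p({\rm tip})=1+k(1)+O(\Ca)$. Multiplying by $1+h$ and using \eqref{lawT} proves (ii).
\end{proof}

\section{Preliminaries}\label{sec3}

\subsection{The Limiting Profile}

\begin{lemma}\label{lemz}
Problems \eqref{defz} and \eqref{defz1} have unique solutions, and $z''\asymp(1+\xi)^{-5/2}$. The operator
$$\cM\phi(\xi)=\frac1{z(\xi)}\int_0^\xi(\xi-s)z''(s)\phi(s)\dd s$$
averages $\phi$ over $(0,\xi)$ with respect to a probability measure, and $\phi_1=z_1/z$ satisfies
\begin{equation}\label{phi1}
\phi_1+\tfrac12\cM\phi_1=-\cM(G/F),\qquad0\le\cM(G/F)\le C\sqrt{1+\xi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z_0=\xi^2/(1+\xi)$. The continuous functions $z\asymp z_0$ on $(0,\infty)$ form a complete space for the metric $\sup|\log(z/\hat z)|$. On it define
$$\mathcal Tz=\int_0^\xi(\xi-s)F(s)(2z(s))^{-1/2}\dd s.$$
Since $(\mathcal Tz_0)''=2^{-1/2}(1+\xi)^{-5/2}$, we have $\mathcal Tz_0\asymp z_0$. If $e^{-c}\hat z\le z\le e^c\hat z$, then $e^{-c/2}\mathcal T\hat z\le\mathcal Tz\le e^{c/2}\mathcal T\hat z$. So $\mathcal T$ is a contraction of this space, and its fixed point is the unique solution of \eqref{defz}. The bound on $z''$ and the identity $\cM1=1$ follow.

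The inequality in \eqref{phi1} holds because $z''G/F=G(2z)^{-1/2}\le C(1+\xi)^{-1/2}$. Integrating twice shows that \eqref{defz1} is equivalent to the equation in \eqref{phi1}. That equation is uniquely solvable, since $\cM$ has norm at most one for the norm $\sup(1+\xi)^{-1/2}|\phi|$.
\end{proof}

In particular, the integrals defining $A$, $A_1$ and $A_2$ converge.

\subsection{Cells and Local Estimates}
Until the end of Section \ref{sec4}, $k\in\mathcal A(h,M)$, constants depend only on $M$ and $\alpha$, and $h$ is small.

We divide $\Omega$ into a chain of cells $Q_j$, $j\in\mathbb Z$, of size $\ell_j$. Let $x_0=0$. For $j<0$ define $x_j$ by $\int_{x_j}^{x_{j+1}}\delta^{-1}\dd x=1$, and put
$$Q_j=\Omega_-\cap\{x_j<x<x_{j+1}\},\qquad\ell_j=\delta(x_j).$$
The rest of the liquid is $D\cap\{\hat x>0\}$, where $\hat x=x-X(\max\{y-h,\frac12\})$. By (A1), $X$ is bounded and Lipschitz for $t\ge\frac14$, and in (P) it has a limit at infinity. In this part we put
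\begin{align*}
&Q_0=\{\max(\hat x,y)<1\},\quad Q_j=\{2^{j-1}<\max(\hat x,y)<2^j\}\ (j\ge1),&&\ell_j=2^j,&&\text{in (P)},\\
&Q_j=\{j<\hat x<j+1\}\ (j\ge0),&&\ell_j=1,&&\text{in (T)}.
\end{align*}
For a function $f$ on $\Omega$ or $\Gamma$, let $|f|_{n,j}$ be the $C^{n,\alpha}$ norm of $f(\ell_j\,\cdot)$ on the part of $\ell_j^{-1}\,\overline{Q_{j-1}\cup Q_j\cup Q_{j+1}}$ where it is defined.

By \eqref{slope}, $\delta_x\asymp t\delta^{-1/2}$ in the film. Hence
\begin{equation}\label{slow}
\log t\text{ and }\log\delta\text{ vary by at most }C\sqrt{\ell_j}\text{ on }Q_j,\qquad j<0.
\end{equation}
In the film we may therefore drop the index $j$ and state bounds for $|f|_n$ in terms of $t$ and $\delta$.

We have $\delta_{xx}=(1+\delta_x^2)^{3/2}Z'$, where $Z'=k$ in (P) and $Z'=k+(Z-t)/r$ in (T). By (A2), $|Z'|\le Ct/\delta$ and $\langle Z''\rangle\le C\delta^{-3/2}$ for $t\le\frac12$. An $x$-interval of length $\delta$ corresponds to a $t$-interval of length comparable to $\varsigma$, so
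\begin{equation}\label{geom}
|\delta_x|_2\le Ct\delta^{-1/2},\qquad|\delta_{xx}|_1\le Ct\delta^{-1},\qquad|t|_3\le Ct.
\end{equation}

The surfaces $\ell_j^{-1}\Gamma$ are uniformly $C^{3,\alpha}$ near $\ell_j^{-1}Q_j$. In the film this is \eqref{geom}. For $t\ge\frac14$, away from the axis, it follows from $X'=\cot\theta$, (A1) and (A2). Near the axis, (A3) shows that $\kappa$ is a $C^{1,\alpha}$ function on the cross-section and that $r\cos\theta=\int_0^r\kappa\,r\dd r$. Thus $\cos\theta\,{\bf e}_r=\nabla\varphi$ with $\Delta\varphi=\kappa$. So $\varphi$ is bounded in $C^{3,\alpha}$, and so is $X$, because $\nabla X=-\nabla\varphi/\sqrt{1-|\nabla\varphi|^2}$.

Let $\mathcal V$ be the space of divergence-free fields in $H^1_{\rm loc}(\overline\Omega)$ which vanish on $\partial D$, are tangent to $\Gamma$, have zero flux through the film, and in (T) are axisymmetric without swirl. We study the problem
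\begin{equation}\label{lin}
-\nabla\cdot\sigma[\bw,q]=\bff\ \text{ in }\Omega,\qquad(\sigma[\bw,q]\nu)_{\tan}=\bb\ \text{ on }\Gamma,\qquad\bw\in\mathcal V.
\end{equation}
Its weak form is
\begin{equation}\label{weak}
2\int_\Omega e(\bw):e(\bphi)=\int_\Omega\bff\cdot\bphi+\int_\Gamma\bb\cdot\bphi
\end{equation}
for all $\bphi\in\mathcal V$ of bounded support. In (T) the data are symmetric, so averaging over $O(2)$ extends \eqref{weak} to test fields without symmetry. The pressure is recovered by de Rham's theorem.

We need two known results. The first holds on John domains, with constants controlled by the John constant \cite{ADM}.

\begin{lemma}\label{lemADM}
Let $O$ be a bi-Lipschitz image of a bounded Lipschitz domain $O_0$. Each $f\in L^2(O)$ of mean zero is the divergence of some $\bphi\in H_0^1(O)$ with $\|\nabla\bphi\|_{L^2}\le C\|f\|_{L^2}$. Each $\bw\in H^1(O)$ is within $H^1$-distance $C\|e(\bw)\|_{L^2}$ of a rigid displacement. Here $C$ depends only on $O_0$ and the bi-Lipschitz constant.
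\end{lemma}

The second is the local Schauder theory for the Stokes system; see \cite{ADN}, and \cite{SS,So2} for the slip condition.

\begin{lemma}\label{lemADN}
Let $(\bw,q)\in H^1\times L^2$ be a weak solution of $-\nabla\cdot\sigma[\bw,q]=\bff$, $\nabla\cdot\bw=0$ in $O\cap B_2$, where $\partial O\cap B_2$ is empty or a $C^{3,\alpha}$ graph. On this graph assume either $\bw=0$, or $\bw\cdot\nu=0$ and $(\sigma[\bw,q]\nu)_{\tan}=\bb$. Then
$$\|\bw\|_{C^{2,\alpha}(O\cap B_1)}+\|\nabla q\|_{C^\alpha(O\cap B_1)}\le C\big(\|\bw\|_{H^1}+\|\bff\|_{C^\alpha}+\|\bb\|_{C^{1,\alpha}}\big),$$
where the norms on the right are taken in $B_2$, and $C$ depends only on $\alpha$ and the $C^{3,\alpha}$ norm of the graph.
\end{lemma}

The rescaled cells are uniformly bi-Lipschitz to a square, an L-shaped domain or a cylinder, and each has a piece of wall of unit size on its boundary. The film cells of (T) are the exception: they are thin rings. For them we use the meridian sections, where $\frac12\le r\le2$, the divergence is $r^{-1}\nabla_{x,y}\cdot(r\bw)$, and $|e(\bw)|$ dominates the planar strain. Put $\cE_j=\int_{Q_j}|e(\bw)|^2$. For $\bw\in\mathcal V$, Lemma \ref{lemADM}, the trace theorem and the condition on the wall give
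\begin{equation}\label{korn}
\int_{Q_j}\big(|\nabla\bw|^2+\ell_j^{-2}|\bw|^2\big)+\ell_j^{-1}\int_{\Gamma\cap\overline{Q_j}}|\bw|^2\le C\cE_j.
\end{equation}
Applying Lemma \ref{lemADN} on balls of radius $c\ell_j$, we obtain for weak solutions of \eqref{lin}
\begin{equation}\label{schauder}
|\bw|_{2,j}+\ell_j^2|\nabla q|_{0,j}\le C\sum_{|i-j|\le2}\big(\cE_i^{1/2}+\ell_i^2|\bff|_{0,i}+\ell_i|\bb|_{1,i}\big).
\end{equation}
For the rings we have used that, by symmetry, such a ball carries at most a fraction $C\ell_j$ of the energy of the rings it meets. This is the factor required by the scaling in three dimensions.

\subsection{A Caccioppoli Inequality and Its Iteration}
The next lemma is a weighted form of the iteration in \cite{LLBY,LX}. Related inequalities for flows in pipes go back to \cite{LS}.

\begin{lemma}\label{lemlin}
There is $\gamma=\gamma(M)>0$ with the following property. Let $(\omega_j)$ be a bounded positive sequence with $\omega_i\le\Lambda e^{\gamma|i-j|}\omega_j$ for all $i,j$, and suppose that $\ell_j^2|\bff|_{0,j}+\ell_j|\bb|_{1,j}\le\omega_j$ for all $j$. Then \eqref{lin} has exactly one solution $\bw$ with $\sup_j\cE_j<\infty$, and
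$$|\bw|_{2,j}+\ell_j^2|\nabla q|_{0,j}\le C\Lambda\omega_j,\qquad j\in\mathbb Z.$$
\end{lemma}

\begin{proof}
Choose Lipschitz functions $\chi_j(x,y)\in[0,1]$ with $|\nabla\chi_j|\le C/\ell_j$, equal to $1$ on $Q_i$ for $i<j$ and to $0$ on $Q_i$ for $i>j$. If $\bw\in\mathcal V$, then $\int_{Q_j}\bw\cdot\nabla\chi_j=0$, because the flux vanishes. By Lemma \ref{lemADM} and \eqref{korn}, there is ${\bf z}_j\in H_0^1(Q_j)$ with
$$\nabla\cdot{\bf z}_j=\bw\cdot\nabla\chi_j,\qquad\|\nabla{\bf z}_j\|_{L^2}^2\le C\cE_j.$$
In (T) we take ${\bf z}_j$ symmetric, by working in the meridian section if $j<0$ and by averaging if $j\ge0$. Then $T_j\bw=\chi_j\bw-{\bf z}_j$ belongs to $\mathcal V$.

Let $\bw$ be a weak solution with $\sup_i\cE_i<\infty$. Fix $j$ and put $E_n=\sum_{|i-j|<n}\cE_i$ for $n\ge1$. The field $\bphi=T_{j+n}\bw-T_{j-n}\bw$ equals $\bw$ on $Q_i$ for $|i-j|<n$ and vanishes for $|i-j|>n$. We insert it in \eqref{weak}. Since $|Q_i|\le C\ell_i^2$ and $|\Gamma\cap\overline{Q_i}|\le C\ell_i$, \eqref{korn} gives
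$$2E_n\le C(E_{n+1}-E_n)+C\sum_{|i-j|\le n}\omega_i\cE_i^{1/2}.$$
By Young's inequality, $E_n\le C_1(E_{n+1}-E_n)+C\sum_{|i-j|\le n}\omega_i^2$. With $\vartheta=C_1/(1+C_1)$ this becomes
$$E_n\le\vartheta E_{n+1}+C\Lambda^2ne^{2\gamma n}\omega_j^2.$$
The number $\vartheta<1$ depends only on $M$, and we fix $\gamma$ so that $\vartheta e^{2\gamma}<1$. As $E_n$ grows at most linearly, iteration yields $\cE_j=E_1\le C\Lambda^2\omega_j^2$. For zero data it yields $\bw=0$, which proves uniqueness.

For existence, replace the data by zero on the cells with $|i|>n$. By \eqref{korn} and the Lax--Milgram theorem, there is a solution in $\{\bw\in\mathcal V:e(\bw)\in L^2(\Omega)\}$. The bound on $\cE_j$ used only the suprema of the data, so it is uniform in $n$. A local weak limit as $n\to\infty$ solves \eqref{weak}, and \eqref{schauder} completes the proof.
\end{proof}

\section{The Proof of Proposition \ref{propS}: Stress Estimates}\label{sec4}

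We use the weight
$$\omega_j=t(x_j)\ \text{ for }j<0,\qquad\omega_j=1\ \text{ in (P)},\quad\omega_j=e^{-\gamma j}\ \text{ in (T)},\ \text{ for }j\ge0.$$
By \eqref{slow}, $|\log(\omega_{j+1}/\omega_j)|$ is bounded, and it exceeds $\gamma$ only on film cells with $\ell_j\ge c$. For small $h$ we have $t\ge c/2$ and hence $\delta_x\ge1/C$ on those cells, so their number is bounded. Thus Lemma \ref{lemlin} applies with $\Lambda\le C$.

\subsection{Estimates of the Auxiliary Functions}

\begin{lemma}\label{lemres}
The pair \eqref{defv} can be modified where $t\ge\frac14$ and extended to $\Omega$ so that the following hold. The field $\bv$ is divergence free, equals $-\be$ on $\partial D$, is tangent to $\Gamma$, and in {\rm(T)} is the Poiseuille flow for large $x$. Moreover $|\bv|_{2,j}+\ell_j^2|\nabla\bar p|_{0,j}\le C$. The residuals $\bff=\nabla\cdot\sigma[\bv,\bar p]$ and $\bb=-(\sigma[\bv,\bar p]\nu)_{\tan}$ satisfy
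\begin{equation}\label{res}
\ell_j^2|\bff|_{0,j}+\ell_j|\bb|_{1,j}\le C\omega_j,
\end{equation}
and in {\rm(T)} also $\ell_j^2|\bv\cdot\nabla\bv|_{0,j}\le C\omega_j$. On $\Gamma\cap\{t\le\frac14\}$,
\begin{equation}\label{resn}
\Big|\frac{\mathrm d}{\mathrm dx}\big(\nu\cdot\sigma[\bv,\bar p]\nu\big)-\frac{3(t+\beta h)}{\delta^3}\Big|_0\le\frac{Ct}{\delta^2}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf (i) The planar computation.} Consider the planar field $\bv^\flat=(\Phi_y,-\Phi_x)$, for either choice of $a$. As a function of $(\delta,y)$, $\Phi$ has $n$-th derivatives bounded by $C_n\delta^{1-n}$. Since $\Phi_{xx}=\Phi_{\delta\delta}\delta_x^2+\Phi_\delta\delta_{xx}$, \eqref{geom} gives
\begin{equation}\label{Pxx}
|\Phi_{xx}|_1\le Ct/\delta.
\end{equation}
Using $\Phi_{yyy}=-3a/\delta^3$, we find
$$\Delta\bv^\flat-\nabla\bar p=(2\Phi_{xxy},\,-\Phi_{xxx}),\qquad\text{so}\qquad|\Delta\bv^\flat-\nabla\bar p|_0\le Ct/\delta^2.$$
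On $\Gamma$ we have $\Phi_{yy}=0$ and $\Phi_{xy}=\delta_x\Phi_{\delta y}(\delta,\delta)$. Therefore, along $\Gamma$,
\begin{equation}\label{Pxy}
|\delta_x\Phi_{xy}|_1\le\frac{Ct}\delta,\qquad\Big|\frac{\mathrm d}{\mathrm dx}\Phi_{xy}\Big|_0\le C\Big(\frac{|\delta_{xx}|_0}\delta+\frac{|\delta_x|_0^2}{\delta^2}\Big)\le\frac{Ct}{\delta^2}.
\end{equation}
With $\tau=(1,\delta_x)/\sqrt{1+\delta_x^2}$ and $\nu=(-\delta_x,1)/\sqrt{1+\delta_x^2}$, the stresses on $\Gamma$ are
\begin{align*}
\tau\cdot\sigma[\bv^\flat,\bar p]\nu&=-\frac{(1-\delta_x^2)\Phi_{xx}+4\delta_x\Phi_{xy}}{1+\delta_x^2},\\
\nu\cdot\sigma[\bv^\flat,\bar p]\nu&=\int_0^x\frac{3a}{\delta^3}\dd x+\frac{(3\delta_x^2-1)\Phi_{xy}+2\delta_x\Phi_{xx}}{1+\delta_x^2}.
\end{align*}
By \eqref{Pxx} and \eqref{Pxy}, this proves \eqref{res} in the film and \eqref{resn} for (P).

{\bf (ii) The film in the tube.} Here $|\Phi|_3\le Ct$, so $|\bv^\flat|_2\le Ct/\delta$. Also $|r^{-1}-1|_2\le C\delta$. Hence $|\bv+\be-\bv^\flat|_2\le Ct$. The vector Laplacian differs from the planar one by terms of order at most one with bounded coefficients, and the meridian components of the strain are the planar ones. Passing from $\bv^\flat$ to $\bv$ thus changes the interior residual by $O(t/\delta^2)$ in $|\cdot|_0$, and the boundary stresses by $O(t/\delta)$ in $|\cdot|_1$. Finally, $|(a-t)\delta^{-3}|_0\le Ct/\delta^2$ and $|\bv\cdot\nabla\bv|_0\le C|\nabla\bv|_0\le Ct/\delta^2$.

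{\bf (iii) The extension.} Write $\bv=r^{2-d}(\Psi_y,-\Psi_x)$ with $\Psi=\Psi_0+\Phi$, where $\Psi_0=-y$ in (P) and $\Psi_0=\frac12(r^2-(1+h)^2)$ in (T). Then $\Psi$ has the constant value $\Psi_\Gamma=-(1-\beta)h$, respectively $\frac12(1-(1+h)^2)$, on $\Gamma$.

Let $\eta_0$ be a smooth cutoff, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put $\eta=\eta_0(Ky/\sqrt{1+x^2})$ in (P) and $\eta=\eta_0(Ky)$ in (T). Take $K=K(M)$ so large that $\eta=0$ near $\Gamma\cap\{t\ge\frac14\}$ and $K>\sup X$. With a cutoff in $x$ on the part $\frac14\le t\le\frac12$ of the film, we pass from $(\Psi,\bar p)$ to $(\eta\Psi_0+(1-\eta)\Psi_\Gamma,\,0)$. In (T) we pass in the same way, on $K\le x\le K+1$, to the stream function and pressure of the Poiseuille flow. That stream function vanishes on the wall and equals $\Psi_\Gamma$ on the axis.

These operations preserve the boundary values. In the modified region $|\bv|_{2,j}+\ell_j^2|\nabla\bar p|_{0,j}\le C$. There, either $\omega_j\ge1/C$, or the flow is Poiseuille and $\bff=\bv\cdot\nabla\bv=0$. This gives the remaining bounds.
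\end{proof}

\subsection{Estimates of the Remainder}

\begin{proof}[Proof of Proposition \ref{propS}]
We seek $(\bu,p)=(\bv+\bw,\bar p+q)$, where $(\bw,q)$ solves \eqref{lin} with the data
$$\bff-\tfrac{\Rey}{1+h}(\bv+\bw)\cdot\nabla(\bv+\bw)\qquad\text{and}\qquad\bb.$$
If $\Rey=0$, Lemmas \ref{lemlin} and \ref{lemres} give a solution with
\begin{equation}\label{west}
|\bw|_{2,j}+\ell_j^2|\nabla q|_{0,j}\le C\omega_j.
\end{equation}
In (T), let $\|\bw\|=\sup_j\omega_j^{-1}|\bw|_{2,j}$. Since $\ell_j,\omega_j\le1$, Lemma \ref{lemres} gives
$$\ell_j^2\,|(\bv+\bw)\cdot\nabla(\bv+\bw)|_{0,j}\le C\omega_j(1+\|\bw\|)^2,$$
with the corresponding Lipschitz bound. For $\Rey\le c_M$ the contraction principle therefore gives a solution satisfying \eqref{west}.

Conditions (I1) and (I2), and the bound at the tip, follow from \eqref{west}. In (P) we use here that $|\nabla p|\le C|(x,y)|^{-2}$ in the bath, and we normalize $p$ to vanish at infinity.

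By \eqref{west}, the $x$-derivative of $\nu\cdot\sigma[\bw,q]\nu$ along the film is $O(t/\delta^2)$ in $|\cdot|_0$. Hence \eqref{resn} holds also for $(\bu,p)$. Multiplying it by $\mathrm dx/\mathrm dt=\cot\theta$, for which $|\cot\theta|_0\le C\sqrt\delta/t$, we get \eqref{key} for $t\le\frac14$. For $t\ge\frac18$, each of $\langle\Sigma'\rangle$, $\langle t\delta^{-3}\cot\theta\rangle$ and $\langle\delta^{-3}\cot\theta\rangle$ is at most $Ct^{-2}$. This proves \eqref{key}. In (T), $\Sigma$ is a radial $C^1$ function near the tip and $\cot\theta(1)=0$, so $S(1)=0$.

It remains to prove continuity. Let $(h_n,\beta_n,k_n)\to(h,\beta,k)$. The surfaces converge locally in $C^3$, since they are bounded in $C^{3,\alpha}$. By \eqref{west}, after extension across the boundary, a subsequence of $(\bu_n,\nabla p_n)$ converges locally in $C^2\times C^0$. The limit $\hat\bu$ solves \eqref{flow} in $\Omega$, has the same flux as $\bu$, and satisfies $|\hat\bu|_{2,j}\le C$. Lemma \ref{lemlin} with a constant weight gives
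$$\sup_j|\hat\bu-\bu|_{2,j}\le C\,\Rey\,\sup_j|\hat\bu-\bu|_{2,j}.$$
Thus $\hat\bu=\bu$ if $c_M$ is small, and $S_n(t)\to S(t)$.
\end{proof}

\section{The Proof of Proposition \ref{propfix}: Construction of the Surface}\label{sec5}

\subsection{A Convex Set of Surfaces}
Let $I=[h_0/2,2h_0]$ and $m=t/(h_0+t)$. Let $\cK$ consist of all $k\in C(\overline J)\cap C^1(J)$ which satisfy $k(0)=0$, (A3) and
\begin{itemize}
\item[(K1)] $0\le k(t)/m(t)\le L\,k(s)/m(s)$ for all $t,s\in(0,\frac12]$;
\item[(K2)] $|Z-\bar Z|\le h_0^{3/4}(1+t)^{-2}$ on $J$, and $|k-\bar k|\le h_0^{3/4}(1+t)^{-2}$ for $t\ge\frac12$;
\item[(K3)] $\langle k'\rangle\le L_1\varrho$ on $J$.
\end{itemize}
In (K3) the weights are formed with $h_0$. Using any $h\in I$ instead changes such bounds only by universal factors.

We shall choose first $L$, then $L_1$, and last $h_0$ and $\Rey$ small. In this section $C$ is universal, $C_L$ depends on $L$ only, and $C_*$ depends on $L$ and $L_1$. The symbol $o(1)$ refers to $h_0\to0$ with $L,L_1$ fixed, uniformly on $I\times\cK$.

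Since $Z$ is affine in $k$, the set $\cK$ is convex. By (K3) and the Arzel\`a--Ascoli theorem, it is compact for locally uniform convergence on $\overline J$. It is nonempty once $L$ and $L_1$ exceed a universal constant. Indeed, with $\delta=h_0+t$, take $Z=(1-h_0^2/\delta^2)\bar Z$ in (P). In (T) take $k'=c\,r\delta^{-3}$, with $c\asymp h_0^2$ determined by (A3). In both cases $k\asymp m$ on $(0,\frac12]$, $|k'|+t|k''|\le C\varrho$, and (K2) holds with $Ch_0$ in place of $h_0^{3/4}$.

Let $(h,k)\in I\times\cK$ and $k_*=\inf_{(0,1/2]}k/m$. By (K2), $k(\frac12)\asymp1$, so (K1) gives $1/(CL)\le k_*\le C$. We claim that
\begin{equation}\label{Zb}
\frac{k_*}C\,\frac{t^2}\delta\le Z\le CLk_*\frac{t^2}\delta,\qquad0<t\le\frac12.
\end{equation}
This is immediate from \eqref{defZ} and (K1), except for the lower bound in (T). There the term $t^2/2$ is negligible for $t\le\sqrt h$, while $Z\ge t/2$ for $t\ge\sqrt h$ by (K2). Since $\bar Z(\frac12)\le\kappa_0/2<\frac34$, it follows that $\cK\subset\mathcal A(h,M)$ with $M=M(L,L_1)$. Also $\beta=Bh^2/\lambda_0=o(1)$.

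So $S$ is defined, and $\langle S\rangle\le C_*(\delta^{-5/2}+\varrho)$. Put $W(t)=\int_0^tS\dd s$. On $(0,\frac12]$ we have, with universal constants,
$$\cot\theta\asymp Z^{-1/2},\qquad\int_0^t\delta^{-5/2}\dd s\asymp h^{-3/2}m,\qquad\int_0^t\varrho\dd s\le Ch^{-1/2}m.$$
Hence \eqref{key} and \eqref{Zb} give, for small $h_0$,
\begin{equation}\label{Wb}
\frac{W_*}C\le\frac{W(t)}{m(t)}\le C\sqrt L\,W_*\quad\text{on }(0,\tfrac12],\qquad W_*=(Lk_*)^{-1/2}h^{-3/2}.
\end{equation}
The improvement from $L$ to $\sqrt L$ is what will make $\cK$ invariant.

\subsection{Definition of the Map}
In (T) put $\psi=r^2$ and $N=0$. In (P) we linearize the gravity term at the static meniscus, and put
$$\psi=\bar k/\sqrt2,\qquad V=\sin^{-3}\bar\theta,\qquad N=\cot\bar\theta-G_h\cot\theta-V(Z-\bar Z).$$
From \eqref{static}, $\bar k'=-\cot\bar\theta$, $\bar k''=V\bar k$ and $\bar k\asymp e^{-t}$. On $(0,6]$ we have $\bar Z\asymp t$ and $V+t|V'|\le Ct^{-3/2}$. For $t\ge\frac12$ we have $|\bar k'|+|V-1|+|V'|\le Ce^{-t}$. We claim that
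\begin{equation}\label{Nb}
\begin{aligned}
|N|&\le C_Lt^{-1/2}\min\{1,h^{3/2}t^{-2}\}&&\text{for }t\le\tfrac12,\\
|N|+|N'|&\le Ch^{3/2}t^{-3}&&\text{for }t\ge\tfrac12.
\end{aligned}
\end{equation}
Since $G_h\le3t/\delta$, each term of $N$ is at most $C_Lt^{-1/2}$ on $(0,\frac12]$. For $Ch^{3/4}\le t\le\frac12$, (K2) gives $Z\asymp\bar Z$. As $\mathrm d\cot\theta/\mathrm dZ=-\sin^{-3}\theta$, Taylor's formula then gives
$$|N|\le Ct^{-5/2}|Z-\bar Z|^2+Ch^3t^{-7/2}\le Ch^{3/2}t^{-5/2}.$$
The second line of \eqref{Nb} follows in the same way from both parts of (K2). In particular,
\begin{equation}\label{Nint}
\int_J|N|\dd t\le C_Lh^{3/8},\qquad\int_0^1t|N|\dd t\le C_Lh^{9/8}.
\end{equation}

In both problems $0\le\psi\le1$ and $1-\psi\le C\sqrt t$, so $|\int_JS\psi\dd t-W(\frac12)|\le C_*/h$. By \eqref{Wb}, we may therefore define $\lambda$ by
\begin{equation}\label{deflam}
\int_J(\lambda S+N)\psi\dd t=\kappa_0.
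\end{equation}
Using also $\int_{\sqrt h}^{1/2}|S|\dd t\le C_*h^{-3/4}$, we obtain
\begin{equation}\label{lamb}
\begin{gathered}
0<\lambda\le C_Lh^{3/2},\qquad\langle\lambda S\rangle\le C_*h^{1/2}\varrho,\\
\frac m{C_L}\le\lambda W\le C_Lm\ \text{ on }(0,\tfrac12],\qquad\lambda W=\kappa_0+o(1)\ \text{ on }[\sqrt h,\tfrac12].
\end{gathered}
\end{equation}

In (T) the new curvature is $\tilde k=\lambda W$. In (P) let $f=\lambda S+N$ and
$$\tilde\zeta(t)=-\int_0^\infty\mathcal G(t,s)f(s)\dd s,\qquad\mathcal G(t,s)=\bar k(t)\bar k(s)\int_0^{\min(t,s)}\bar k^{-2}.$$
Then $\tilde\zeta''-V\tilde\zeta=f$, $\tilde\zeta(0)=0$, and $\tilde\zeta'(0)=-\int_Jf\psi\dd t=-\sqrt2$. We set $\tilde Z=\bar Z+\tilde\zeta$ and $\tilde k=\tilde Z'$. Thus $\tilde Z(0)=\tilde k(0)=0$ and
\begin{equation}\label{newk}
\tilde k'=\lambda S+\mathcal R,\qquad\mathcal R=-G_h\cot\theta+V(\tilde Z-Z).
\end{equation}
In both problems, $\tilde k=k$ implies \eqref{red}.

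\subsection{Invariance}

\begin{lemma}\label{leminv}
There are universal $L$ and $L_1$ such that, for small $h_0$ and $\Rey$, we have $\tilde k\in\cK$ and $|\tilde Z-\bar Z|\le C_*h(1+t)^{-2}$. Here $\tilde Z$ corresponds to $\tilde k$ by \eqref{defZ}.
\end{lemma}

\begin{proof}
{\bf (i) The tube.} By \eqref{deflam}, $2\int_0^1\tilde kr\dd t=\int_0^1\tilde k'r^2\dd t=1$. Together with $S(1)=0$, this is (A3). By \eqref{Wb}, (K1) holds with the constant $C\sqrt L$, which is at most $L$ for large $L$. Condition (K3) is contained in \eqref{lamb}. Next,
$$|1-\tilde k(t)|=\lambda\Big|\int_t^1Sr^2\dd s-\int_0^tS(1-r^2)\dd s\Big|\le C_*\big((h/\delta)^{3/2}+h\big),$$
and
$$r(\tilde Z-t)=\int_0^t(\tilde k-1)r\dd s=-\int_t^1(\tilde k-1)r\dd s.$$
Using the first integral for $t\le\frac12$ and the second for $t\ge\frac12$, we get $|\tilde Z-t|\le C_*h$. So (K2) holds.

{\bf (ii) The plate: proof of (K2).} We have $0\le\mathcal G(t,s)\le C\min\{t,s,1\}e^{-|t-s|}$. By \eqref{key} and \eqref{Nb}--\eqref{lamb},
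$$\int_J|f|\dd t\le C_L,\qquad\int_0^1t|f|\dd t\le C_*h,\qquad|f|\le C_*h^{3/2}t^{-2}\ \text{ for }t\ge\tfrac12.$$
Therefore
\begin{equation}\label{zetab}
|\tilde\zeta|\le\min\{C_Lt,\ C_*h(1+t)^{-2}\}.
\end{equation}
For $t\ge\frac12$ the equation gives $|\tilde\zeta''|\le C_*ht^{-2}$, and interpolation gives the same bound for $\tilde\zeta'$. This proves (K2).

{\bf (iii) The plate: proof of (K1).} On $(0,\frac12]$ we have $G_h\cot\theta+VZ\le C_L\delta^{-1/2}$ and $\int_0^t\delta^{-1/2}\dd s\le Cm\sqrt\delta$. Since $|\tilde Z|\le C_Lt$, integrating \eqref{newk} gives $|\tilde k|\le C_L(m+\sqrt t)$. Hence $V|\tilde Z|\le C_L(mt^{-1/2}+1)\le C_L\delta^{-1/2}$. Integrating \eqref{newk} again, we obtain
\begin{equation}\label{kW}
|\tilde k-\lambda W|\le C_Lm\sqrt\delta\quad\text{on }(0,\tfrac12].
\end{equation}
Thus $\tilde k=(1+o(1))\lambda W$ for $t\le\sqrt h$. For $\sqrt h\le t\le\frac12$, \eqref{Nint}, \eqref{lamb} and \eqref{zetab} give
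$$\tilde k-\bar k=\tilde\zeta'=-\sqrt2+\lambda W+\int_0^t(N+V\tilde\zeta)\dd s=o(1).$$
So $\lambda W/C\le\tilde k\le C\lambda W$ on all of $(0,\frac12]$, with $C$ universal. By \eqref{Wb}, (K1) holds with the constant $C\sqrt L$. We now fix $L$ so that $C\sqrt L\le L$.

{\bf (iv) The plate: proof of (K3).} By \eqref{kW} and (K2), on $(0,6]$ we have
$$|Z|+|\tilde Z|+t|k|+t|\tilde k|\le C_Lt^2/\delta.$$
With the lower bound for $Z$, this gives $|\mathcal R|+t|\mathcal R'|\le C_L\delta^{-1/2}$ there. By \eqref{lamb} and \eqref{newk}, $\langle\tilde k'\rangle\le C_L\varrho$ for $t\le4$.

For $t\ge4$, let $\chi$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. On $\mathbb R$ consider
$$f_1=(\chi\tilde\zeta)''-\chi\tilde\zeta=\chi f+\chi(V-1)\tilde\zeta+2\chi'\tilde\zeta'+\chi''\tilde\zeta.$$
By the bound on $\langle S\rangle$, \eqref{Nb} and step (ii), for all real $t$ and $s$,
\begin{align*}
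|f_1(t)|&\le C_*h(1+|t|)^{-2},\\
|f_1(t)-f_1(s)|&\le C_*h|t-s|^\alpha\big((1+|t|)^{-2-\alpha}+(1+|s|)^{-2-\alpha}\big).
\end{align*}
Convolution with $e^{-|t|}$ preserves both bounds up to a constant. So they hold for $\chi\tilde\zeta=-\frac12e^{-|\cdot|}*f_1$, and then for $(\chi\tilde\zeta)''$. Hence $\langle\tilde k'\rangle\le\langle\bar k'\rangle+C_*ht^{-2}\le C\varrho$ for $t\ge4$.

Neither of the two final constants depends on $L_1$, so (K3) holds once $L_1\ge C_L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propfix}]
Let $\tilde h$ be the point of $I$ nearest to $h+\lambda_0-\lambda$. By Lemma \ref{leminv}, $(h,k)\mapsto(\tilde h,\tilde k)$ maps the compact convex set $I\times\cK$ into itself. By Proposition \ref{propS} and dominated convergence, $S$ and $N$ depend continuously on $(h,k)$ in $L^1(J)$. Hence $\lambda$ and each value $\tilde k(t)$ are continuous in $(h,k)$. Since $\cK$ is compact, the map is continuous.

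The Schauder--Tychonoff theorem gives a fixed point. It satisfies \eqref{red} and \eqref{outer}, and $\tilde h=h$ implies \eqref{alt}.
\end{proof}

\section{The Proof of Proposition \ref{propasy}: Asymptotics of the Thickness}\label{sec6}

In this section constants depend only on $M$.

\subsection{The Inner Expansion}
By \eqref{slope} and \eqref{key},
\begin{equation}\label{Srel}
S=\frac t{\delta^3\sqrt{2Z}}\,\big(1+O(\delta)\big),\qquad0<t\le\frac12.
\end{equation}
On $(0,h)$ we thus have $S\asymp h^{-5/2}$, while $G_h\cot\theta=O(h^{-1/2})$. By (A1), (A2) and \eqref{defZ}, $\sup_{(0,h)}k\asymp1$. Integrating \eqref{red} therefore gives $\lambda\asymp h^{3/2}$.

For $t=h\xi\le\frac12$ put
$$\varepsilon=\frac{Bh^2}\lambda=O(\sqrt h),\qquad\phi(\xi)=\log\frac{Z(h\xi)}{\lambda^{2/3}z(\xi)}.$$
Note that $\delta=h(1+\xi)$, and that $|\phi|\le C$ by \eqref{slope}. Equation \eqref{red} becomes
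\begin{equation}\label{kp}
k'=\lambda^{2/3}h^{-2}z''(\xi)\,e^{-\phi/2}\Big(1+O(\delta)-\varepsilon\frac GF\big(1+O(\delta)\big)\Big).
\end{equation}
By \eqref{defZ}, $\int_0^tk\dd s=Z+O(t^2)=Z(1+O(\delta))$. By \eqref{phi1}, $\varepsilon\cM(G/F)=O(\sqrt\delta)$. Integrating \eqref{kp} twice, and using that $\delta$ is increasing, we obtain
\begin{equation}\label{eqphi}
e^\phi=\cM\big(e^{-\phi/2}\big)-\varepsilon\,\cM\big(e^{-\phi/2}G/F\big)+O(\delta).
\end{equation}
Since $\phi$ is bounded, this implies $|\phi-\log\cM(e^{-\phi/2})|\le C\sqrt\delta$. As $\cM$ is an average,
$$\sup_{(0,\xi]}|\phi|\le\frac12\sup_{(0,\xi]}|\phi|+C\sqrt\delta,\qquad\text{so}\qquad|\phi|\le C\sqrt\delta.$$
We can now expand the exponentials in \eqref{eqphi}, which gives $\phi+\frac12\cM\phi=-\varepsilon\cM(G/F)+O(\delta)$. Subtracting $\varepsilon$ times \eqref{phi1} and taking suprema in the same way, we arrive at
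\begin{equation}\label{phiexp}
\phi=\varepsilon\phi_1+O(\delta).
\end{equation}
Hence $e^\phi=1+\varepsilon\phi_1+O(\delta)$, which is \eqref{inner}.

\subsection{The Tube}
Here $\varepsilon=0$, so \eqref{kp} and \eqref{phiexp} give
\begin{equation}\label{kpT}
k'=\lambda^{2/3}h^{-2}z''(t/h)+O(h^{3/2}\delta^{-3/2}).
\end{equation}
This holds for $\frac12\le t\le1$ too, where every term is $O(h^{3/2})$. The first term on the right is $O(h^{3/2}\delta^{-5/2})$. Condition (A3) therefore yields
$$1=\int_0^1k'(1-t)^2\dd t=\frac{A\lambda^{2/3}}h+O(h),$$
which is the first formula in \eqref{lawT}. Using (A3) and \eqref{kpT} once more,
$$k(1)-1=\int_0^1k'(2t-t^2)\dd t=2\lambda^{2/3}\int_0^\infty\xi z''\dd\xi+O(h^{3/2}).$$
This is the second formula.

\subsection{The Plate}
Since $Z'=k$, we have $(\sin\theta)'=k\cot\theta$. By \eqref{red} and \eqref{key},
$$\Big(\frac{k^2}2+\sin\theta\Big)'=k\Big(\lambda S+\frac{h^3}{\delta^3}\cot\theta\Big)=\frac{\lambda t+h^3}{\delta^3}(\sin\theta)'+O(\lambda\varrho).$$
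The function $k^2/2+\sin\theta$ vanishes at $t=0$ and tends to $1$ at infinity. Also $\lambda\int_J\varrho\dd t=O(h)$. We integrate over $J$ and then by parts, using
$$(\lambda t+h^3)\delta^{-3}=\lambda h^{-2}\big(F+\varepsilon(1-G)\big)(\xi).$$
After the integration by parts, the range $t\ge\frac12$ contributes $O(\lambda)$. Hence
$$1=\frac\lambda{h^2}\int_0^{1/(2h)}\sin\theta\,(-F'+\varepsilon G')\dd\xi+O(h).$$
By \eqref{phiexp},
$$\sin\theta=\sqrt{Z(2-Z)}=\lambda^{1/3}\sqrt{2z}\,\Big(1+\frac\varepsilon2\phi_1+O\big(h(1+\xi)\big)\Big).$$
We have $|F'|+|G'|\le C(1+\xi)^{-3}$ and $\sqrt z+|\phi_1|\le C\sqrt{1+\xi}$. So the error term, the term of order $\varepsilon^2$ and the extension of the integrals to infinity each contribute $O(h)$. Finally,
$$-\int_0^\infty F'\sqrt{2z}\dd\xi=\int_0^\infty z''z'\dd\xi=\frac{A^2}2.$$
We conclude that
$$h^2=\lambda^{4/3}\Big(\frac{A^2}2+\varepsilon A_1+O(h)\Big).$$
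In particular $\varepsilon=h^2/\lambda=\frac12A^2\lambda^{1/3}+O(h)$. Substituting this and taking the square root gives \eqref{lawP}. The proof of Proposition \ref{propasy} is complete.\qed

\end{document}
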